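# LAMINATIONS AND WEAKLY $q$-PSEUDOCONCAVE SUBMANIFOLDS OF $\mathbb{CP}^n$ WITH $2q>n$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that a compact subset of $\mathbb{CP}^n$ laminated by complex manifolds of dimension $q>n/2$ is a single algebraic submanifold. No transversal regularity is assumed, so $\mathbb{CP}^n$ with $n\ge3$ contains no Levi-flat hypersurface even of class $C^0$. The result follows from a compactness theorem for complete weakly $q$-pseudoconcave submanifolds of arbitrary codimension, which also holds in Hermitian symmetric spaces.

## 1. INTRODUCTION.

Let $\mathbf G$ be a compact connected Kähler manifold of complex dimension $n$, with complex structure $J$, distance $d$ and curvature tensor $R$, whose holomorphic bisectional curvature
$$B_u(v)=\langle R(v,u)u,v\rangle+\langle R(Jv,u)u,Jv\rangle \tag{1}$$
is nonnegative. For fixed $u$ this is a hermitian form in $v$. As in [KW], we denote by $\ell$ the least complex rank of $B_u$ over all $u\ne0$. We assume $\ell\ge1$. The Ricci curvature is then positive, so $\mathbf G$ is simply connected [Ko].

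The main example is $\mathbb{CP}^n$, where $\ell=n$. A quadric of dimension $n\geq 3$ has $\ell=n-1$, and a Grassmannian of subspaces of $\mathbb C^N$ has $\ell=N-1$.

Polyakov [P] obtained sharp estimates for $\bar\partial_{\mathbf M}$ on regular $q$-pseudoconcave CR manifolds of higher codimension. The larger class of weakly $q$-pseudoconcave manifolds, also defined there, includes the Levi-flat ones. For these the basic question is whether compact examples exist in projective space at all. Estimates for $\bar\partial$ and $\bar\partial_{\mathbf M}$ have been the main tool, and the known answers depend on smoothness. Here we settle the question for $2q>n$, in every codimension and with no smoothness assumption.

We first fix the terminology.

Let $\iota:\mathbf M\to\mathbf G$ be a $C^\infty$ immersion of a connected real manifold without boundary. We give $\mathbf M$ the induced metric, with distance $d_{\mathbf M}$ and second fundamental form $A$. We put $T^c_x(\mathbf M)=T_x(\mathbf M)\cap JT_x(\mathbf M)$. The Levi form in the direction of a normal vector $\theta$ at $x$ is
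$$L_\theta(v)=\langle A(v,v)+A(Jv,Jv),\theta\rangle,\qquad v\in T^c_x(\mathbf M). \tag{2}$$
If a function $\rho$ vanishes on $\mathbf M$ and has gradient $\theta$ at $x$, then (2) is a negative multiple of the complex Hessian of $\rho$. So (2) is the Levi form of [H], [P], up to a positive factor.

We call $\mathbf M$ *weakly $q$-pseudoconcave at $x$* if, for every normal vector $\theta$, we have $L_\theta\le0$ on some $q$-dimensional complex subspace of $T^c_x(\mathbf M)$. We omit "at $x$" when this holds at all points. A complex submanifold of dimension $q$ has $L_\theta=0$ and is weakly $q$-pseudoconcave.

We say that $\mathbf M$ has *bounded geometry* if it is complete and $A$ and $\nabla A$ are bounded.

A closed subset $\mathbf K$ of an open set in $\mathbf G$ is a *lamination of dimension $q$*, where $1\le q<n$, if the following conditions hold.

(i) Every point has a relatively open neighborhood in $\mathbf K$ which is a union of pairwise disjoint graphs of holomorphic maps $\Delta^q\to\Delta^{n-q}$, in some holomorphic coordinates defined near the closed unit polydisc $\overline{\Delta}{}^n$. These graphs are called plaques.

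(ii) The intersection of any two plaques is open in both.

The plaques fit together into connected, injectively immersed complex manifolds, called leaves. Nothing is assumed about the dependence of a plaque on the transversal parameter. A *Levi-flat hypersurface* is a topological real hypersurface which is a lamination of dimension $n-1$. For $C^2$ hypersurfaces this is equivalent to the vanishing of the Levi form.

Our main result is the following.

**Theorem 1.** *Let $\mathbf K\subset\mathbf G$ be a nonempty compact lamination of dimension $q$, and let*
$$2(n-q)<\ell. \tag{3}$$
*Then $\mathbf K$ consists of one leaf, and this leaf is a compact simply connected complex submanifold. In particular, a compact lamination of dimension $q>n/2$ in $\mathbb{CP}^n$ is a smooth algebraic variety.*

Theorem 1 has the following consequences.

(a) There is no compact Levi-flat hypersurface, of any regularity, in $\mathbb{CP}^n$ for $n\ge3$, or in any $\mathbf G$ with $\ell\ge3$.

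(b) There is none in a complex submanifold of $\mathbb{CP}^N$ of dimension greater than $N/2+1$, for instance in a smooth projective hypersurface of dimension at least $4$.

(c) Under condition (3), every compact Levi-flat CR submanifold of CR dimension $q$ in $\mathbf G$ is complex.

(d) Under condition (3), a continuous foliation of an open set $U\subset\mathbf G$ which is a lamination of dimension $q$ has no leaf relatively compact in $U$. Thus every leaf of a singular holomorphic foliation of dimension $q$ accumulates on the singular set.

We obtain Theorem 1 by applying the next theorem to one leaf at a time.

**Theorem 2.** *Let $\iota:\mathbf M\to\mathbf G$ be a weakly $q$-pseudoconcave immersed submanifold of bounded geometry, and let (3) hold. Then $\mathbf M$ is compact and simply connected, and $\iota$ is an embedding.*

Theorem 2 also excludes exceptional CR orbits in weakly pseudoconcave CR manifolds (Proposition 4.3). In projective space Theorem 1 has a local form, which applies to laminations with singularities.

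**Theorem 3.** *Let $\mathbf P\subset\mathbb{CP}^n$ be a linear subspace of dimension $2m+1$, and let $\mathbf K$ be a lamination of dimension $n-m$ in a neighborhood of $\mathbf P$. Then in a smaller neighborhood of $\mathbf P$ the set $\mathbf K$ is empty or is a closed complex submanifold.*

In $\mathbb{CP}^n$ the inequality $2q>n$ of Theorem 2 is sharp. An abelian variety of dimension $q$ is immersed in $\mathbb{CP}^{2q}$ by a generic projection, and its universal cover is noncompact and of bounded geometry. Theorem 1 fails whenever $2q<n$, as is shown by the Levi-flat manifold
$$\mathbb{CP}^q\times S^1\subset\mathbb{CP}^q\times\mathbb{CP}^1\subset\mathbb{CP}^{2q+1}.$$
For laminations, only the case $n=2q$ is left. We do not decide it. It includes the problem of minimal sets and Levi-flat hypersurfaces in $\mathbb{CP}^2$ (see [CLS], [FS]).

For $\mathbb{CP}^n$ with $n\ge3$, Lins Neto [LN] excluded real analytic Levi-flat hypersurfaces and exceptional minimal sets of holomorphic foliations of codimension one. Siu excluded sufficiently smooth Levi-flat hypersurfaces in [S1] and studied Hermitian symmetric spaces in [S2]. The cases of $C^2$ and Lipschitz hypersurfaces are treated by Cao, Shaw and Wang [CSW] and by Cao and Shaw [CS].

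In higher codimension the closest result is that of Ni and Wolfson [NW]. They excluded real analytic Levi-flat submanifolds of CR codimension one in the range $2q>n$, using a Lefschetz theorem and Haefliger's theorem on analytic foliations. Kaufmann [Ka] showed that transversally Lipschitz laminations of small codimension in $\mathbb{CP}^n$ carry no foliation cycles other than those coming from compact leaves.

Smooth generic Levi-flat manifolds of higher codimension are studied in [B1]. Smooth Levi-flat hypersurfaces and holomorphic foliations with positive normal bundle in other ambient manifolds are studied in [B2] and [AB]. These three papers cover cases outside Theorem 1. All the nonexistence results just listed require some transversal regularity, and we know of no earlier one for arbitrary laminations.

For a *compact* complex manifold immersed in $\mathbb{CP}^n$, Theorem 2 is due to Fulton and Hansen [FH], and we follow their way of deducing embeddedness from connectedness. The index estimate of Section 2 goes back to Frankel [Fr]. It was used for connectedness theorems on compact submanifolds in [SW], [KW], [NW] and [FMR]. Lemma 3.3 is a version of the mountain pass theorem with second order information of Fang and Ghoussoub [FG]. We include proofs of the index estimate and of this lemma.

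The new step is to prove connectedness for noncompact submanifolds, where the Palais–Smale condition is unavailable, and to use it to show that they are compact after all.

## 2. INDEX OF THE ENERGY $E$.

Fix $\varrho>0$ smaller than the injectivity radius of $\mathbf G$. For an integer $k\ge2$ and $p=(z_0,\dots,z_k)\in\mathbf G^{k+1}$, put
$$E(p)=k\sum_{i=1}^k d(z_{i-1},z_i)^2.$$
This function is smooth near the compact set $\{E\le k\varrho^2\}$. A point $p$ of that set determines a broken geodesic $\gamma_p:[0,1]\to\mathbf G$ with $\gamma_p(i/k)=z_i$, and $E(p)=\int_0^1|\dot\gamma_p|^2dt$ (cf. [Mi], §16). For any $p$ and any Lipschitz path $\gamma$ with $\gamma(i/k)=z_i$, the Cauchy–Schwarz inequality gives
$$d(z_0,z_k)^2\le E(p)\le\int_0^1|\dot\gamma|^2dt. \tag{4}$$

**Proposition 2.1.** *Let $\mathbf M_0$ and $\mathbf M_1$ be germs of submanifolds at $z_0$ and $z_k$, weakly $q_0$-pseudoconcave and weakly $q_1$-pseudoconcave at these points respectively. Let $p=(z_0,\dots,z_k)$ be a critical point of the restriction of $E$ to $\mathbf M_0\times\mathbf G^{k-1}\times\mathbf M_1$, with $0<E(p)<k\varrho^2$. Then the Hessian of this restriction at $p$ has at least*
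$$\mu=q_0+q_1-2n+\ell+1$$
*negative eigenvalues.*

We need an elementary lemma.

**Lemma 2.2.** *Let $I$ be a real quadratic form on a complex vector space of complex dimension $\mu$. If $I(W)+I(JW)<0$ for all $W\ne0$, then $I$ has at least $\mu$ negative eigenvalues.*

**Proof.** Let $V$ be the sum of the nonnegative eigenspaces of $I$. The hypothesis gives $V\cap JV=0$. Hence $\dim_{\mathbb R}V\le\mu$. $\square$

**Proof of Proposition 2.1.** By the first variation formula, $\gamma=\gamma_p$ is an unbroken nonconstant geodesic, orthogonal to $\mathbf M_0$ and $\mathbf M_1$ at its ends. Put $\theta_0=-\dot\gamma(0)$ and $\theta_1=\dot\gamma(1)$.

Let $W$ be a parallel vector field along $\gamma$ with $W(j)$ tangent to $\mathbf M_j$ for $j=0,1$. Choose a variation $\gamma_s$ with variation field $W$ and with ends on $\mathbf M_0$ and $\mathbf M_1$. The second derivative of $\int|\dot\gamma_s|^2dt$ at $s=0$ equals $2I(W)$, where
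$$I(W)=-\int_0^1\langle R(W,\dot\gamma)\dot\gamma,W\rangle\,dt+\sum_{j=0}^1\langle A_j(W(j),W(j)),\theta_j\rangle \tag{5}$$
and $A_j$ is the second fundamental form of $\mathbf M_j$. The second inequality in (4) holds for every $\gamma_s$ and is an equality for $s=0$. Therefore the Hessian, evaluated on the vector $(W(i/k))_{i=0}^k$, is at most $2I(W)$. This vector determines $W$, so it suffices to find $\mu$ negative eigenvalues of $I$.

Choose complex subspaces $V_j\subset T^c(\mathbf M_j)$ of dimension $q_j$ on which $L_{\theta_j}\le0$. Since $V_j$ is complex and orthogonal to $\dot\gamma(j)$, it is orthogonal to $J\dot\gamma(j)$ as well. Parallel transport along $\gamma$ is complex linear and preserves the orthogonal complement of $\dot\gamma$ and $J\dot\gamma$, which has complex dimension $n-1$. Hence the parallel fields with $W(0)\in V_0$ and $W(1)\in V_1$ form a complex space $\mathcal W$ of dimension at least $q_0+q_1-n+1$.

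For $W\in\mathcal W$, formulas (1), (2) and (5) give
$$I(W)+I(JW)=-\int_0^1B_{\dot\gamma}(W)\,dt+L_{\theta_0}(W(0))+L_{\theta_1}(W(1))\le-\int_0^1B_{\dot\gamma}(W)\,dt.$$
The kernel of $B_{\dot\gamma(0)}$ has dimension at most $n-\ell$. So $\mathcal W$ has a complex subspace of dimension at least $\mu$ on which $B_{\dot\gamma(0)}(W(0))>0$ for $W\ne0$. Since $B\ge0$ everywhere, Lemma 2.2 applies on this subspace. $\square$

**Corollary 2.3.** *Let $\mathbf M_j\subset\mathbf G$ be weakly $q_j$-pseudoconcave for $j=0,1$, with $q_0+q_1\ge2n-\ell$. If $d(x,y)$ attains a minimum on $\mathbf M_0\times\mathbf M_1$, then $\mathbf M_0\cap\mathbf M_1\neq\emptyset$.*

**Proof.** Otherwise, subdividing a shortest geodesic with $k$ large gives, by (4), a minimum point of the restricted energy with $0<E<k\varrho^2$. This contradicts Proposition 2.1, since $\mu\ge1$. $\square$

## 3. CONNECTEDNESS OF $\mathcal U_\delta$.

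For immersions $\iota_j:\mathbf M_j\to\mathbf G$, $j=0,1$, and $\delta>0$, put
$$\mathcal U_\delta=\{(x,y)\in\mathbf M_0\times\mathbf M_1:\ d(\iota_0x,\iota_1y)<\delta\}.$$
For noncompact manifolds these sets take the place of the fibre product of $\iota_0$ and $\iota_1$.

**Proposition 3.1.** *Let $\mathbf M_j$ be connected, weakly $q_j$-pseudoconcave and of bounded geometry, with $q_0+q_1>2n-\ell$. Then for every $\delta>0$ any two points of $\mathcal U_\delta$ are joined by a path in $\mathcal U_\delta$.*

The proof uses three lemmas. The first two show that a path can be pushed down past almost critical points of index at least two, by an amount independent of the length of the path.

**Lemma 3.2.** *Let $Q$ be a quadratic form with at least two negative eigenvalues on a Euclidean space. Let $\lambda$ be a linear form, and let $\sigma>0$. Then*
$$S=\{v:\ |v|=1,\ Q(v)<0,\ \lambda(v)<\sigma\}$$
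*is nonempty and path connected.*

**Proof.** The set $S_0=\{v:|v|=1,\ Q(v)<0,\ \lambda(v)=0\}$ is contained in $S$. It is nonempty, because $\ker\lambda$ meets any plane on which $Q$ is negative definite. It deformation retracts onto the unit sphere of the sum of the negative eigenspaces of $Q|_{\ker\lambda}$. Thus $S_0$ is either path connected or has two path components, interchanged by $v\mapsto-v$.

Let $v\in S$. The $Q$-orthogonal complement of $v$ also contains a vector with $Q<0$. So $v$ lies in a plane on which $Q$ is negative definite. The part of the unit circle of this plane where $\lambda<\sigma$ is connected. It lies in $S$, and it contains $v$ and two opposite points of $S_0$. Hence $v$ is joined in $S$ to every path component of $S_0$. $\square$

**Lemma 3.3.** *Let $Y$ be a Riemannian manifold, $f:Y\to[0,\infty)$ a continuous function, and $b>0$. Assume the following.*

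*(i) Every curve of finite length in $\{f\le2b\}$ has a limit in $Y$.*

*(ii) On $\{f<2b\}$ the function $f$ is smooth, and its first three derivatives along unit speed geodesics are bounded by a constant $C$.*

*(iii) For every $a'>0$ there is $\epsilon>0$ such that, wherever $a'\le f\le b$ and $|\nabla f|\le\epsilon$, the Hessian $H$ of $f$ has at least two eigenvalues less than $-\epsilon$.*

*Let $0<a<b$. If two points of $\{f<a\}$ are joined by a path in $\{f<b\}$, then they are joined by a path in $\{f<a\}$.*

**Proof.** Call the points $p_0$ and $p_1$. Let $c<b$ be the infimum of $\max f\circ\alpha$ over all paths $\alpha$ from $p_0$ to $p_1$. Suppose that $c\ge a$. Choose $a'$ and $a''$ with
$$\max\{f(p_0),f(p_1)\}<a'<a''<a,$$
and take $\epsilon$ from (iii). Fix $r>0$ with $Cr\le\min\{\epsilon/4,b/2\}$, and put $\tau=\epsilon/(8C^2)$.

By (i) and (ii), geodesics starting in $\{f\le b\}$ exist up to length $r$ and stay in $\{f<2b\}$. Along curves in that set, $|\nabla f|$ is Lipschitz with constant $C$. If $v$ is a unit vector at a point $p\in\{f\le b\}$ and $H(v,v)<-\epsilon$, Taylor's formula gives
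$$f(\exp_p sv)\le f(p)+s\,df(v)-\epsilon s^2/4,\qquad 0\le s\le r. \tag{6}$$

Now choose $\eta>0$ so small that $c+2\eta<b$ and
$$c':=\max\left\{c+2\eta-\frac{\epsilon r^2}4,\ \ a''+\eta,\ \ c+2\eta-\frac{\tau\epsilon^2}{64}\right\}<c. \tag{7}$$
Take a path $\alpha:[0,1]\to\{f<c+\eta\}$ from $p_0$ to $p_1$. We deform it in two steps.

*First step.* Consider the sets
$$T_1=\{t:\ f(\alpha(t))\ge a'',\ |\nabla f(\alpha(t))|\le\epsilon/2\},$$
$$T=\{t:\ f(\alpha(t))>a',\ |\nabla f(\alpha(t))|<\epsilon\}.$$
The set $T_1$ is a compact subset of the open set $T\subset(0,1)$. Choose finitely many disjoint closed intervals $I_j\subset T$ whose interiors cover $T_1$. Choose a continuous function $\chi:[0,1]\to[0,1]$ equal to $1$ on $T_1$ and to $0$ outside these interiors.

For $t\in I_j$, let $S_t$ be the set of unit vectors $v$ at $\alpha(t)$ with
$$H(v,v)<-\epsilon,\qquad df(v)<\eta/r.$$
By (iii) and Lemma 3.2, applied to $Q(v)=H(v,v)+\epsilon|v|^2$, each $S_t$ is nonempty and connected. The set $\Sigma_j=\{(t,v):t\in I_j,\ v\in S_t\}$ is open in the unit sphere bundle over $I_j$. Its projection onto $I_j$ is open and has connected fibres. So $\Sigma_j$ is connected, and therefore path connected.

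Choose a path $(t(s),v(s))$ in $\Sigma_j$ from the fibre over the left end of $I_j$ to the fibre over the right end. Replace $\alpha|_{I_j}$ by
$$s\mapsto\exp_{\alpha(t(s))}\big(r\chi(t(s))\,v(s)\big).$$
Since $\chi$ vanishes at the ends of each $I_j$, this gives a new path $\beta$ from $p_0$ to $p_1$.

Every point $p'$ of $\beta$ is obtained from a point $\alpha(t)$ by moving along a geodesic of length $r\chi(t)$. By (6), we have $f(p')\le c+2\eta$. Moreover, at least one of the following cases occurs.

1. We have $t\in T_1$. Then $f(p')\le c+2\eta-\epsilon r^2/4$.
2. We have $f(\alpha(t))<a''$. Then $f(p')\le a''+\eta$.
3. We have $|\nabla f(\alpha(t))|>\epsilon/2$. Then $|\nabla f(p')|\ge\epsilon/4$.

*Second step.* Move $\beta$ by the flow of $-\nabla f$ for time $\tau$. The flow exists by (i) and (ii), and it does not increase $f$. Along a trajectory, $|\nabla f|$ changes by at most $C^2\tau=\epsilon/8$. So in the third case $f$ decreases by at least $\tau\epsilon^2/64$.

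Adding the trajectories of $p_0$ and $p_1$, on which $f<a'$, we obtain a path from $p_0$ to $p_1$ with $f\le c'$. By (7), this contradicts the definition of $c$. Hence $c<a$. $\square$

**Lemma 3.4.** *Under the assumptions of Proposition 3.1, let $Y=\mathbf M_0\times\mathbf G^{k-1}\times\mathbf M_1$ and*
$$f(x,z_1,\dots,z_{k-1},y)=E(\iota_0x,z_1,\dots,z_{k-1},\iota_1y).$$
*If $2b<k\varrho^2$, then $f$ satisfies the assumptions of Lemma 3.3.*

**Proof.** The manifold $Y$ is complete, which gives (i).

It is isometrically immersed in $\mathbf G^{k+1}$, with second fundamental form $A_Y$ equal to the sum of $A_0$ and $A_1$. A unit speed geodesic of $Y$, viewed as a curve in $\mathbf G^{k+1}$, has acceleration given by $A_Y$. This acceleration and its covariant derivative are bounded, because $A_Y$ and $\nabla A_Y$ are. The derivatives of $E$ are bounded on the compact set $\{E\le k\varrho^2\}$. This gives (ii).

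To prove (iii), we use the formulas
$$df=dE|_{T(Y)},\qquad H(\xi,\xi)=\operatorname{Hess}E(\xi,\xi)+dE(A_Y(\xi,\xi)). \tag{8}$$
Suppose that (iii) fails for some $a'$. Then there are points $p_\nu\in Y$ with $a'\le f(p_\nu)\le b$ and $|\nabla f(p_\nu)|\le1/\nu$, at which the second smallest eigenvalue of $H$ is at least $-1/\nu$.

The sequence $p_\nu$ may have no limit point in $Y$. However, after passing to a subsequence, its image in $\mathbf G^{k+1}$ converges to a point $p=(z_0,\dots,z_k)$. We may also assume that the tangent spaces and second fundamental forms of $\mathbf M_0$ and $\mathbf M_1$ at the end points converge.

Denote the limits at $z_0$ by $\Pi$ and $A'$. They are the tangent space and the second fundamental form at $z_0$ of the germ
$$\mathbf M_0'=\{\exp_{z_0}(v+\tfrac12A'(v,v)):\ v\in\Pi,\ |v|\text{ small}\}.$$
This germ is weakly $q_0$-pseudoconcave at $z_0$. Indeed, any $\theta\perp\Pi$ is a limit of normal vectors $\theta_\nu$ of $\mathbf M_0$. The complex $q_0$-planes on which $L_{\theta_\nu}\le0$ have a limit point, and this is a complex $q_0$-plane in $\Pi$ on which $L_\theta\le0$. Define $\mathbf M_1'$ at $z_k$ in the same way.

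Passing to the limit in (8), we find that $p$ is a critical point of $E$ on $\mathbf M_0'\times\mathbf G^{k-1}\times\mathbf M_1'$. Its Hessian has at most one negative eigenvalue, and $a'\le E(p)\le b$. This contradicts Proposition 2.1, since $\mu\ge2$. $\square$

**Proof of Proposition 3.1.** Let $(x_0,y_0)$ and $(x_1,y_1)$ belong to $\mathcal U_\delta$. Join them by a smooth path $(x_s,y_s)$ in $\mathbf M_0\times\mathbf M_1$. Since $\mathbf G$ is simply connected, there is a Lipschitz map $h:[0,1]^2\to\mathbf G$ such that
$$h(s,0)=\iota_0x_s,\qquad h(s,1)=\iota_1y_s,$$
and such that $h(0,\cdot)$ and $h(1,\cdot)$ are shortest geodesics of constant speed.

Let $\Lambda$ be a Lipschitz constant of $h$. Choose $b>\max\{\Lambda^2,\delta^2\}$, and then choose $k$ with $k\varrho^2>2b$. The points
$$p_s=\big(x_s,\ h(s,1/k),\dots,h(s,(k-1)/k),\ y_s\big)$$
form a path in $Y$. By (4) we have $f(p_s)<b$, while $f(p_0)<\delta^2$ and $f(p_1)<\delta^2$.

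By Lemmas 3.3 and 3.4, the points $p_0$ and $p_1$ are joined in $\{f<\delta^2\}$. By the first inequality in (4), the projection of that path to $\mathbf M_0\times\mathbf M_1$ lies in $\mathcal U_\delta$. $\square$

## 4. COMPACTNESS OF $\mathbf M$.

We apply Proposition 3.1 with $\mathbf M_0=\mathbf M_1=\mathbf M$. The next lemma separates the pairs near the diagonal from the pairs on different sheets of $\mathbf M$.

**Lemma 4.1.** *Suppose that the closed ball of radius $r$ about $x\in\mathbf M$ is compact and that $|A|\le\kappa$ on it. There is $r_0\in(0,r)$, depending only on $\mathbf G$, $r$ and $\kappa$, such that*
$$d(\iota x,\iota y)\ge\tfrac12d_{\mathbf M}(x,y)\qquad\text{whenever }d_{\mathbf M}(x,y)\le r_0. \tag{9}$$

**Proof.** Let $d_{\mathbf M}(x,y)<\min\{r,\varrho\}$, and join $x$ to $y$ by a shortest unit speed geodesic of $\mathbf M$. In normal coordinates of $\mathbf G$ centered at $\iota x$, it is a curve $w(s)$ with $w(0)=0$, $|w'(0)|=1$ and $|w''|\le C(\mathbf G,\kappa)$. Hence
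$$d(\iota x,w(s))=|w(s)|\ge s-Cs^2/2\ge s/2$$
for $s\le1/C$. $\square$

**Proof of Theorem 2.** Take $r_0$ for which (9) holds at all $x\in\mathbf M$, and put $\delta=r_0/2$. By (3) and Proposition 3.1, the set $\mathcal U_\delta\subset\mathbf M\times\mathbf M$ is connected.

The continuous function $d_{\mathbf M}$ vanishes on the diagonal, which lies in $\mathcal U_\delta$. By (9), it does not take the value $r_0$ on $\mathcal U_\delta$. Hence $d_{\mathbf M}<r_0$ on all of $\mathcal U_\delta$. Using (9) again, we obtain
$$d_{\mathbf M}(x,y)\le2\,d(\iota x,\iota y)\qquad\text{whenever }d(\iota x,\iota y)<\delta. \tag{10}$$
In particular, $\iota$ is injective.

Cover $\mathbf G$ by finitely many sets of diameter less than $\delta$. By (10), their preimages are bounded in $\mathbf M$. So $\mathbf M$ is bounded and complete, hence compact, and $\iota$ is an embedding.

The universal cover of $\mathbf M$ satisfies the same assumptions. Its map to $\mathbf G$ is therefore injective, and $\mathbf M$ is simply connected. $\square$

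**Lemma 4.2.** *Let $\mathbf K$ be a lamination and let $F\subset\mathbf K$ be compact. Then $A$ and $\nabla A$ of the leaves are bounded on $F$. There is also $r>0$ such that, for every $x\in F$, the closed ball of radius $r$ about $x$ in its leaf is compact.*

**Proof.** There are finitely many of the neighborhoods in the definition of a lamination, and a number $t<1$, such that their parts lying over $t\Delta^q$ cover $F$. Fix $t'\in(t,1)$.

The maps defining the plaques take values in $\Delta^{n-q}$. By Cauchy's estimates, their derivatives of each order are bounded on $t'\overline{\Delta}{}^q$, uniformly over all plaques. This bounds $A$ and $\nabla A$.

A curve in a leaf that starts over $t\Delta^q$ and is shorter than a fixed positive number stays in the compact part of its plaque lying over $t'\overline{\Delta}{}^q$. This gives the second statement. $\square$

**Proof of Theorem 1.** By Lemma 4.2 with $F=\mathbf K$, every leaf has bounded geometry. It is weakly $q$-pseudoconcave, so by Theorem 2 it is a compact simply connected submanifold. Any two leaves meet by Corollary 2.3, so there is only one leaf. In $\mathbb{CP}^n$ it is algebraic by Chow's theorem. $\square$

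Statements (a), (b) and (c) of the introduction follow at once. In (d), the closure of a relatively compact leaf is a compact lamination. Hence it is one compact simply connected leaf. By Reeb's stability theorem the nearby leaves are compact, which contradicts Corollary 2.3.

We next treat CR manifolds that need not be Levi-flat. A *CR orbit* of a CR manifold $\mathbf M$ is the set of points that can be reached from a given point by flows of sections of $T^c(\mathbf M)$.

**Proposition 4.3.** *Let $\mathbf M\subset\mathbf G$ be a compact $C^\infty$ weakly $q$-pseudoconcave CR submanifold, and let (3) hold. Then $\mathbf M$ has exactly one compact CR orbit. It lies in the closure of every orbit, and all other orbits have larger dimension.*

**Proof.** Consider the vector fields $\Phi_*Z$, where $Z$ is a section of $T^c(\mathbf M)$ and $\Phi$ is a composition of flows of such sections. By Sussmann's theorem [Su], the orbits are connected injectively immersed submanifolds, and these fields span their tangent spaces. In particular, the dimension of the orbit through a point is lower semicontinuous.

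Every orbit $\mathcal O$ is weakly $q$-pseudoconcave. To see this, note that for a section $v$ of $T^c(\mathbf M)$ the Kähler condition gives $\nabla_vv+\nabla_{Jv}Jv=J[Jv,v]$. So on both $\mathcal O$ and $\mathbf M$ the Levi form is
$$L_\theta(v)=\langle J[Jv,v],\theta\rangle.$$
If $\theta$ is normal to $\mathcal O$, then $\langle\cdot,\theta\rangle$ vanishes on $T(\mathbf M)\cap JT(\mathbf M)$. Hence there is a vector $\theta'$ normal to $\mathbf M$ with $\langle\cdot,\theta'\rangle=\langle\cdot,\theta\rangle$ on $JT(\mathbf M)$. The Levi form of $\mathcal O$ in the direction $\theta$ then equals that of $\mathbf M$ in the direction $\theta'$.

Let $F$ be a nonempty closed union of orbits. Let $e$ be the least dimension of an orbit in $F$, and let $F_e$ be the union of the orbits of dimension $e$ in $F$. By semicontinuity, $F_e$ is compact.

At $x_0\in F_e$, choose fields $Z_1,\dots,Z_e$ of the above kind spanning the tangent space of the orbit. For $x\in F_e$ near $x_0$, the maps
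$$t\mapsto\exp(t_1Z_1)\circ\dots\circ\exp(t_eZ_e)(x)$$
embed a fixed ball of $\mathbb R^e$ onto an open subset of the orbit of $x$. Their derivatives are uniformly bounded, and their differentials are uniformly injective. By compactness of $F_e$, every orbit in $F_e$ has bounded geometry. So it is compact by Theorem 2.

By Corollary 2.3, there is at most one compact orbit. It remains to take for $F$ the closure of an orbit, and then $F=\mathbf M$. $\square$

## 5. LAMINATIONS NEAR A LINEAR SUBSPACE.

In this section $\mathbf G=\mathbb{CP}^n$, with the Fubini–Study metric of diameter $\pi/2$. The subspace $\mathbf P$ and the lamination $\mathbf K$ are as in Theorem 3. The leaves are no longer complete, so we add to the energy two terms that keep the end points near $\mathbf P$.

Let $U_t$ be the open $t$-neighborhood of $\mathbf P$. Fix $\rho<\varrho$ so small that $\mathbf K$ is defined near $\overline U_{2\rho}$ and the nearest point projection $\operatorname{pr}:U_{2\rho}\to\mathbf P$ is continuous. Put $\tau=\rho^2/8$, and fix $k$ with $k\varrho^2>8$. For a leaf $\mathbf L$, define on $Y=\mathbf L\times\mathbf P^{k+1}\times\mathbf L$ the function
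$$f(x,z_0,\dots,z_k,y)=\frac{d(x,z_0)^2}{\tau}+E(z_0,\dots,z_k)+\frac{d(z_k,y)^2}{\tau}.$$
On $\{f\le8\}$ we have $x,y\in\overline U_\rho$. There $f$ is the energy of a broken geodesic $\gamma:[-\tau,1+\tau]\to\mathbf G$ from $x$ to $y$, with $\gamma([0,1])\subset\mathbf P$. In particular,
$$d(x,y)^2\le(1+2\tau)f. \tag{11}$$

**Lemma 5.1.** *The function $f$ satisfies the assumptions of Lemma 3.3 with $b=4$.*

**Proof.** Conditions (i) and (ii) follow from Lemma 4.2 with $F=\mathbf K\cap\overline U_{2\rho}$, as in Lemma 3.4.

The limiting argument of Lemma 3.4 reduces (iii) to the following claim. Let the end points vary on two germs whose tangent spaces at $x$ and $y$ are complex of codimension $m$, and whose Levi forms vanish there. Then the Hessian at a critical point with $0<f\le4$ has at least two negative eigenvalues.

At such a point $\gamma$ is a geodesic on each of the intervals $[-\tau,0]$, $[0,1]$ and $[1,1+\tau]$. Its end velocities are normal to the germs, and the jumps of $\dot\gamma$ at $0$ and $1$ are normal to $\mathbf P$. The end velocities are not both zero. Otherwise $\dot\gamma(0+)$ would be both tangent and normal to $\mathbf P$, and $\gamma$ would be constant.

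Since $\mathbf P$ is totally geodesic, the continuous parallel fields $W$ along $\gamma$ that are tangent to $\mathbf P$ on $[0,1]$ form a complex space of dimension $2m+1$. Tangency to the two germs imposes $2m$ complex linear conditions on $W$.

The hermitian product of $W$ and $\dot\gamma$ is constant on each of the three intervals, and it does not jump at $0$ or $1$. Equality of its values at the two ends is a nontrivial linear relation among the $2m$ conditions. So the fields satisfying all the conditions form a complex space of dimension at least $2$.

For such a field, choose a variation equal to $\exp(sW)$ on $[0,1]$, with ends on the germs. It keeps $\gamma([0,1])$ in $\mathbf P$, and its second variation has no corner terms. Thus (5) holds, with the integral taken over $[-\tau,1+\tau]$. The bisectional curvature of $\mathbb{CP}^n$ is positive, so
$$I(W)+I(JW)=-\int_{-\tau}^{1+\tau}B_{\dot\gamma}(W)\,dt<0\qquad(W\ne0).$$
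As in Proposition 2.1, the Hessian is bounded above by $2I$. Lemma 2.2 proves the claim. $\square$

**Proof of Theorem 3.** By Lemmas 4.1 and 4.2, there is $r_0$ such that (9) holds in every leaf, for all $x\in\mathbf K\cap\overline U_\rho$. Choose $\delta<\rho/5$ so small that $3\delta<\pi/2$ and that $a=(2/\tau+10)\delta^2$ satisfies
$$a<4,\qquad(1+2\tau)a<r_0^2/4.$$
These choices do not depend on the leaf.

Let $\mathbf L$ be a leaf, and let $\mathbf L'$ be a component of $\mathbf L\cap U_{\rho/5}$ in the leaf topology. Take $x,y\in\mathbf L'\cap U_\delta$ with $d(x,y)<\delta$, and join them by a path $y_s$ in $\mathbf L'$.

The points of $\mathbf P$ at distance $\pi/2$ from $\operatorname{pr}x$ form a complex hyperplane of $\mathbf P$. Perturbing $\operatorname{pr}y_s$ with fixed ends, we obtain a path $\zeta_s$ in $\mathbf P$ that avoids this hyperplane and satisfies $d(\zeta_s,y_s)<\rho/5$. The shortest geodesic from $\operatorname{pr}x$ to $\zeta_s$ depends continuously on $s$. Dividing it into $k$ equal parts gives a path
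$$p_s=(x,\operatorname{pr}x,\dots,\zeta_s,y_s)$$
in $Y$, on which
$$f(p_s)\le\frac{16}{25}+\frac{\pi^2}4<4,\qquad f(p_0)<a,\qquad f(p_1)<a.$$

By Lemmas 3.3 and 5.1, the points $p_0$ and $p_1$ are joined in $\{f<a\}$. By (11), the two end points stay at distance less than $r_0/2$ in $\mathbf G$ along this new path. By (9), their distance in $\mathbf L$ never equals $r_0$. As in the proof of (10), we conclude that
$$d_{\mathbf L}(x,y)\le2\,d(x,y).$$

Consequently, a sequence in $\mathbf L'\cap U_\delta$ that converges in $U_\delta$ is a Cauchy sequence in $\mathbf L$. By Lemma 4.2 it converges in $\mathbf L$, and its limit belongs to $\mathbf L'$. Thus $\mathbf L'\cap U_\delta$ is a closed complex submanifold of $U_\delta$.

If this submanifold is nonempty, its distance to $\mathbf P$ is attained. So it meets $\mathbf P$, by Corollary 2.3. The intersection is a compact analytic subset of $\mathbf P$ of dimension at least $m+1$, and any two such subsets of $\mathbb{CP}^{2m+1}$ meet. Different sets $\mathbf L'$ are disjoint, so at most one of them meets $U_\delta$. $\square$

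**Corollary 5.2.** *Let $n\ge2m+1$, and let $\Sigma\subset\mathbb{CP}^n$ be a closed set of zero $2(n-2m-1)$-dimensional Hausdorff measure. Then every nonempty lamination of codimension $m$ in $\mathbb{CP}^n\setminus\Sigma$ is a complex submanifold. In particular, for $n\ge3$ the singular set of a Levi-flat hypersurface in $\mathbb{CP}^n$ has positive $(2n-6)$-dimensional measure.*

**Proof.** Project from a point $z\notin\Sigma$. The image of $\Sigma$ in $\mathbb{CP}^{n-1}$ again has zero measure of the same dimension. It therefore misses almost every linear subspace of codimension $n-2m-1$ (cf. [Sh]). Thus $z$ lies on a linear subspace of dimension $2m+1$ disjoint from $\Sigma$, and Theorem 3 applies. $\square$
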